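# A proof of Lie's conjecture on transitive Lie algebras of vector fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1893 Sophus Lie conjectured that every finite-dimensional transitive complex Lie algebra of vector fields can be written, in suitable local coordinates, with coefficients that are polynomials in the coordinates and in exponentials of linear functions. We prove this in every dimension. Polynomials alone suffice if the Lie algebra is algebraic, whatever the isotropy subalgebra, or if its derived algebra is transitive. We also prove the real form of the conjecture for Lie algebras with quasi-split Levi factor.

## 1. Introduction

Lie classified finite-dimensional Lie algebras of point and contact vector fields in low dimensions. Later work completed his lists, for example the classification of real irreducible contact algebras by Doubrov and Komrakov [DK]. Every transitive algebra in these lists can be written with polynomials and exponentials (over $\mathbb R$, also sines and cosines).

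In high dimensions a complete list is out of reach. Lie observed the above property for complex algebras in up to three variables, and conjectured that it holds in any number of variables [LE]. See [D1, D2] for modern accounts.

### Previous results

* Transitive nilpotent algebras have polynomial coefficients in suitable coordinates (Kawski [Ka], Grabowski [Gr]).
* Polynomial coefficients also exist if the algebra comes from a transitive algebraic group action on a variety containing an open affine space, such as a flag variety (see [D2]).
* Draisma [D1] proved the conjecture for a class of algebras that includes the solvable ones. Grabowska and Grabowski [GG] gave a constructive geometric proof in the solvable case.
* In general, the coefficients can be made *quotients* of exponential polynomials (see Gromada and Pošta [GP, §4.1]).

The general case is posed as an open problem in [D2]. According to [GP], Draisma expected it to be false. To my knowledge it was open even for simple Lie algebras.

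### New results

Let $\mathfrak g$ be a finite-dimensional Lie algebra of germs of analytic vector fields at a point $o$ of an $n$-dimensional manifold. It is *transitive* if its values at $o$ span the tangent space. Let $\mathfrak h$ be the subalgebra of fields vanishing at $o$.

**Theorem A (Lie's conjecture).** *Let $\mathfrak g$ be complex and transitive, and put $d=\dim\mathfrak g/(\mathfrak h+[\mathfrak g,\mathfrak g])$. There are holomorphic coordinates $x_1,\dots,x_n$ centred at $o$ in which all coefficients of all fields of $\mathfrak g$ lie in*
$$\mathbb C[\,x_1,\dots,x_n,\ e^{\lambda x_1},\dots,e^{\lambda x_d}\ :\ \lambda\in\mathbb C\,].$$

The number $d$ of exponentiated variables cannot be lowered in general (Proposition 9).

**Theorem B.** *Let $\mathfrak g$ be complex and transitive. The coefficients can be made polynomial in each of the following cases:*

1. *$\mathfrak g$ is isomorphic to the Lie algebra of a linear algebraic group;*
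2. *$[\mathfrak g,\mathfrak g]$ is transitive.*

Case 1 puts no condition on $\mathfrak h$, which need not correspond to a closed subgroup. In particular, every transitive local action of a complex semisimple Lie algebra is polynomial in suitable coordinates.

**Theorem C.** *Let $\mathfrak g$ be real and transitive, with quasi-split Levi subalgebra. There are analytic coordinates in which all coefficients lie in the real algebra generated by the functions $x_i$, $e^{\lambda x_i}$, $\cos\lambda x_i$, $\sin\lambda x_i$, for $\lambda\in\mathbb R$.*

Here *quasi-split* means that the complexification has a Borel subalgebra defined over $\mathbb R$. This includes split algebras, complex semisimple algebras regarded as real, and the zero algebra.

### The idea

The difficulty is to remove denominators. For a polynomial $f$ with $f(0)=1$, consider the following copy of $\mathfrak{sl}_2$:
$$\partial_u,\qquad u\partial_u+t\partial_t,\qquad u^2\partial_u+2ut\,\partial_t+\frac{t}{f(y)}\,\partial_y .$$
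The denominator occurs only in a term divisible by $t$, and the hypersurface $t=0$ is invariant. The substitution $t=sf(y)^2$ turns these fields into
$$\partial_u,\qquad u\partial_u+s\partial_s,\qquad u^2\partial_u+\bigl(2us-2s^2f'(y)\bigr)\partial_s+sf(y)\,\partial_y .$$
They are now polynomial, and the former polar set $f=0$ has become invariant.

In Section 4 we show that every transitive action of a reductive algebra has coordinates in which the same substitution works. In Section 5 the invariance of the former polar set allows a second rescaling, which removes the poles coming from the unipotent radical. Section 6 reduces the general case to the algebraic one.

## 2. Conventions and quoted results

Let $\mathbb K=\mathbb R$ or $\mathbb C$. A *pair* $(\mathfrak g,\mathfrak h)$ consists of a finite-dimensional Lie algebra over $\mathbb K$ and a subalgebra. Let $n$ be the codimension of $\mathfrak h$. A *realization* of the pair is a homomorphism $\varphi$ from $\mathfrak g$ to the germs of analytic vector fields at a point $o\in\mathbb K^n$ such that
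$$\mathfrak h=\{\xi:\varphi(\xi)(o)=0\}.$$

We use the following classical results.

**Realization theorem** (Lie; see [GS], [D2], [GP]). *Every pair has a realization, unique up to an analytic change of coordinates. Its kernel is the largest ideal of $\mathfrak g$ contained in $\mathfrak h$.*

It therefore suffices to construct one realization of the required form for each pair. Our coefficient rings are invariant under translations, so the base point need not be the origin.

**Chevalley's theorem** ([Bo, §7]). *Let $\mathfrak k$ be a subalgebra of the Lie algebra of a linear algebraic group in characteristic zero. Let $\hat{\mathfrak k}$ be the smallest algebraic subalgebra containing it. Then $[\hat{\mathfrak k},\hat{\mathfrak k}]=[\mathfrak k,\mathfrak k]$, and this subalgebra is algebraic.*

**Local structure theorem** (Brion–Luna–Vust [BLV]; in this form see [Kn, §2] or [Ti, §4]). *Let a connected complex reductive group $G$ act on a smooth irreducible variety $M$. There are a parabolic subgroup $P=L\ltimes U$, with Levi subgroup $L$ and unipotent radical $U$, and an $L$-stable locally closed subvariety $Z\subset M$, such that:*

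* *the action map $U\times Z\to M$ is an open embedding;*
* *$[L,L]$ acts trivially on $Z$.*

We also use Ado's theorem and standard facts on algebraic groups [Bo]. One of these is Mostow's theorem [Mo]: a linear algebraic group over $\mathbb K$ is the semidirect product of a reductive (Levi) $\mathbb K$-subgroup and its unipotent radical, and every reductive $\mathbb K$-subgroup lies in such a Levi subgroup.

## 3. Realizations in stages

Let $G$ be a Lie group over $\mathbb K$ with Lie algebra $\mathfrak g$, and let $\mathfrak k\subset\mathfrak g$ be a subalgebra of codimension $m$. A *chart* for $(\mathfrak g,\mathfrak k)$ is an analytic germ $\sigma:(\mathbb K^m,o)\to(G,1)$ such that the image of $d\sigma_o$ is a complement to $\mathfrak k$.

Put $\omega=d\sigma\,\sigma^{-1}$. For each $\xi\in\mathfrak g$ there are a unique germ of a vector field $X_\xi$ and a unique germ of a $\mathfrak k$-valued function $\eta_\xi$ such that
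$$\operatorname{Ad}(\sigma)\xi=\omega(X_\xi)+\eta_\xi. \tag{1}$$

The next lemma is the standard infinitesimal form of induction in stages.

**Lemma 1.** *Let $\mathfrak h\subset\mathfrak k$ be a subalgebra, and let $\rho$ be a realization of $(\mathfrak k,\mathfrak h)$ in variables $v$. Let $x$ denote the variables of a chart for $(\mathfrak g,\mathfrak k)$. Then*
$$\varphi(\xi)=X_\xi+\rho(\eta_\xi(x))$$
*is a realization of $(\mathfrak g,\mathfrak h)$ in the variables $(x,v)$.*

*Proof.* Let $K\subset G$ be the connected immersed subgroup with Lie algebra $\mathfrak k$. The map $(\kappa,x)\mapsto\kappa\sigma(x)$ is a local isomorphism from $K\times\mathbb K^m$ to $G$ at $(1,o)$. By (1), the left-invariant field $\xi$ on $G$ corresponds to the sum of $X_\xi$ and the left-invariant field $\eta_\xi(x)$ on $K$. Taking brackets gives
$$X_{[\xi,\zeta]}=[X_\xi,X_\zeta],\qquad \eta_{[\xi,\zeta]}=X_\xi\eta_\zeta-X_\zeta\eta_\xi+[\eta_\xi,\eta_\zeta]. \tag{2}$$
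Hence $\varphi$ is a homomorphism.

By (1), $X_\xi(o)=0$ if and only if $\xi\in\mathfrak k$, and in that case $\eta_\xi(o)=\xi$. So $\varphi(\xi)$ vanishes at the base point exactly when $\xi\in\mathfrak h$. The number of variables is $\dim\mathfrak g/\mathfrak h$. ∎

## 4. Reductive Lie algebras

In this section $G$ is a connected complex reductive group and $\mathfrak h\subset\mathfrak g$ is any subalgebra. For a parabolic subgroup $P=L\ltimes U$ we write
$$\mathfrak g=\mathfrak u^-\oplus\mathfrak l\oplus\mathfrak u,\qquad \mathfrak p=\mathfrak l\oplus\mathfrak u,$$
where $\mathfrak u^-$ is the Lie algebra of the opposite unipotent radical.

**Lemma 2.** *After replacing $\mathfrak h$ by a conjugate, there is a parabolic subgroup $P=L\ltimes U$ such that $\mathfrak l_0:=\mathfrak p\cap\mathfrak h$ satisfies:*

(a) $[\mathfrak l,\mathfrak l]\subset\mathfrak l_0\subset\mathfrak l$;

(b) $\mathfrak g=\mathfrak h+\mathfrak p+\mathfrak c$, *where $\mathfrak c$ is the centralizer of $\mathfrak l_0$ in $\mathfrak u^-$.*

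*Proof.* Let $H$ be the connected algebraic subgroup with Lie algebra $\hat{\mathfrak h}$. Apply the local structure theorem to $M=G/H$. The variety $Z$ is smooth and irreducible, because $U\times Z$ is open in $M$.

Let $L_1\supset[L,L]$ be the kernel of the action of $L$ on $Z$. The torus $L/L_1$ acts faithfully on $Z$, hence freely on a dense open subset $Z^\circ$. After conjugating $\mathfrak h$, we may assume that the base point $z$ of $G/H$ lies in $Z^\circ$.

Since $U\times Z\to M$ is injective, the stabilizer of $z$ in $P$ is $L_1$. Moreover $\mathfrak g/\hat{\mathfrak h}=T_zM=\mathfrak u\cdot z+T_zZ$, and $L_1$ acts trivially on $T_zZ$. Thus
$$\mathfrak p\cap\hat{\mathfrak h}=\mathfrak l_1,\qquad [\mathfrak l,\mathfrak l]\subset\mathfrak l_1\subset\mathfrak l,\qquad [\mathfrak l_1,\mathfrak g]\subset\mathfrak p+\hat{\mathfrak h}. \tag{3}$$

We deduce (a) and (b) from (3). The algebra $[\mathfrak l,\mathfrak l]$ is perfect and lies in $\hat{\mathfrak h}$. It therefore lies in $[\hat{\mathfrak h},\hat{\mathfrak h}]\subset\mathfrak h$. Since $\mathfrak l_0\subset\mathfrak l_1$, this proves (a).

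The algebra $\mathfrak l_1$ is the sum of $[\mathfrak l,\mathfrak l]$ and a subspace of the centre of $\mathfrak l$, so it acts completely reducibly on $\mathfrak g$. Hence
$$[\mathfrak l_1,\mathfrak g]=[\mathfrak l_1,[\mathfrak l_1,\mathfrak g]]\subset\mathfrak p+[\hat{\mathfrak h},\hat{\mathfrak h}]\subset\mathfrak p+\mathfrak h .$$
Complete reducibility also gives
$$\mathfrak u^-=(\mathfrak u^-)^{\mathfrak l_1}+[\mathfrak l_1,\mathfrak u^-]\subset\mathfrak c+\mathfrak p+\mathfrak h .$$
This proves (b). ∎

The following proposition is the main step.

**Proposition 3.** *Let $m=\dim\mathfrak g/\mathfrak h$. There are a polynomial $F$ on $\mathbb C^m$, a point $o$ with $F(o)=1$, and a morphism of varieties $\sigma:\{F\ne0\}\to G$ such that:*

* *$\sigma$ is a chart for $(\mathfrak g,\mathfrak h)$ at $o$;*
* *for every $\xi\in\mathfrak g$, the field $X_\xi$, the function $\eta_\xi$ and the function $X_\xi(F)/F$ are polynomial.*

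*Proof.* The assertion is invariant under conjugation of $\mathfrak h$, so we may assume the conclusions of Lemma 2.

**Step 1: the chart.** Call a cocharacter of the centre of $L$ *positive* if all its weights on $\mathfrak u^-$ are strictly positive. Its weights on $\mathfrak u$ are then strictly negative. The positive cocharacters are the lattice points of a nonempty open cone, so their derivatives span the centre of $\mathfrak l$.

By (a), we can choose positive cocharacters $\mu_1,\dots,\mu_r$ whose derivatives $a_1,\dots,a_r$ form a basis of a complement $\mathfrak a$ to $\mathfrak l_0$ in $\mathfrak l$. By (b), we can choose a linear subspace $\mathfrak y\subset\mathfrak c$ complementary to $\mathfrak h+\mathfrak p$ in $\mathfrak g$. Then
$$\mathfrak p=\mathfrak l_0\oplus\mathfrak a\oplus\mathfrak u,\qquad \mathfrak g=\mathfrak h\oplus\mathfrak y\oplus\mathfrak a\oplus\mathfrak u. \tag{4}$$
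For $y\in\mathfrak y$, $t\in(\mathbb C^*)^r$ and $u\in\mathfrak u$, put
$$\mu(t)=\mu_1(t_1)\cdots\mu_r(t_r),\qquad \sigma(y,t,u)=e^y\,\mu(t)\,e^u .$$
This is a morphism, since $\mathfrak y\subset\mathfrak u^-$. By (4) it is a chart at the point $y=0$, $t=(1,\dots,1)$, $u=0$.

**Step 2: equation (1) in this chart.** The left logarithmic derivative of $e^y$ and the right logarithmic derivative of $e^u$ are the linear maps
$$A_y=\sum_{k\ge0}\frac{(-\operatorname{ad}y)^k}{(k+1)!}:\ \mathfrak y\to\mathfrak g,\qquad B_u=\sum_{k\ge0}\frac{(\operatorname{ad}u)^k}{(k+1)!}:\ \mathfrak u\to\mathfrak u .$$
Both sums are finite. The map $B_u$ is unipotent, so $B_u^{-1}$ is also polynomial in $u$.

Using (4), define $D_y\in\operatorname{End}(\mathfrak g)$ by
$$D_y|_{\mathfrak h}=\operatorname{Ad}(e^{-y})|_{\mathfrak h},\qquad D_y|_{\mathfrak y}=A_y,\qquad D_y|_{\mathfrak a\oplus\mathfrak u}=\mathrm{id}.$$
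It is polynomial in $y$, and $D_0=\mathrm{id}$. Put $f(y)=\det D_y$, so that $f(0)=1$. Because $y$ commutes with $\mathfrak l_0$, *the map $D_y$ is the identity on all of $\mathfrak p$.*

Fix $\xi\in\mathfrak g$, and denote the components of $X_\xi$ by $\dot y,\dot t_j,\dot u$. Applying $\operatorname{Ad}(e^{-y})$ to (1) gives
$$\operatorname{Ad}(\mu(t))\operatorname{Ad}(e^u)\xi
=D_y\Bigl(\eta_\xi+\dot y+\sum_j\frac{\dot t_j}{t_j}a_j+\operatorname{Ad}(\mu(t))B_u\dot u\Bigr). \tag{5}$$

If $r=0$, then $\mathfrak l_0=\mathfrak l$, so $\mathfrak c=0$ and $\mathfrak y=0$. Equation (5) becomes $\operatorname{Ad}(e^u)\xi=\eta_\xi+B_u\dot u$, and the proposition holds with $F=1$. From now on let $r\ge1$.

**Step 3: locating the denominators.** Decompose
$$\operatorname{Ad}(e^u)\xi=\xi_-+\xi_0+\xi_{\mathfrak a}+\xi_+\ \in\ \mathfrak u^-\oplus\mathfrak l_0\oplus\mathfrak a\oplus\mathfrak u .$$
All four terms are polynomial in $u$. Since the $\mu_j$ are positive, $\operatorname{Ad}(\mu(t))\xi_-$ is polynomial in $(t,u)$ and divisible by $t_1$. By Cramer's rule,
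$$D_y^{-1}\operatorname{Ad}(\mu(t))\xi_-=\frac{t_1}{f}\,R$$
for a $\mathfrak g$-valued polynomial $R(y,t,u)$. Write $R=R_{\mathfrak h}+R_{\mathfrak y}+R_{\mathfrak a}+R_{\mathfrak u}$ according to (4).

The rest of the left side of (5) is $\xi_0+\xi_{\mathfrak a}+\operatorname{Ad}(\mu(t))\xi_+$. It lies in $\mathfrak p$, so it is fixed by $D_y^{-1}$. Applying $D_y^{-1}$ to (5) and comparing components, we obtain
$$\begin{aligned}
\eta_\xi&=\xi_0+\frac{t_1}{f}R_{\mathfrak h},\\
\dot y&=\frac{t_1}{f}R_{\mathfrak y},\\
\sum_j\frac{\dot t_j}{t_j}a_j&=\xi_{\mathfrak a}+\frac{t_1}{f}R_{\mathfrak a},\\
\dot u&=B_u^{-1}\Bigl(\xi_++\frac{t_1}{f}\operatorname{Ad}(\mu(t))^{-1}R_{\mathfrak u}\Bigr).
\end{aligned}\tag{6}$$
The restriction of $\operatorname{Ad}(\mu(t))^{-1}$ to $\mathfrak u$ is polynomial in $t$, again by positivity. So the only denominator on the right side of (6) is the displayed $f$.

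**Step 4: removing the denominators.** Replace the coordinate $t_1$ by $s$, where
$$t_1=s\,f(y)^2 .$$
This is a change of coordinates near the base point, at which $s=1$. Since $t_1/f=sf$, all right sides of (6) are polynomial in $(y,s,t_2,\dots,t_r,u)$. So are the functions
$$\frac{X_\xi f}{f}=s\,df(R_{\mathfrak y}),\qquad \frac{X_\xi s}{s}=\frac{\dot t_1}{t_1}-2\,\frac{X_\xi f}{f}.$$
Thus $X_\xi$ and $\eta_\xi$ are polynomial in the new coordinates.

Put $F=f\,s\,t_2\cdots t_r$. Then $F(o)=1$, and $\sigma$ is a morphism on $\{F\neq0\}$. Finally, $X_\xi(F)/F$ is the sum of the logarithmic derivatives of the factors of $F$, each of which is polynomial. ∎

## 5. Algebraic Lie algebras

The next lemma is a variant of the known results on nilpotent and solvable algebras [Ka, Gr, D1, GG]. It holds over both $\mathbb R$ and $\mathbb C$.

**Lemma 4.** *Let $(\mathfrak k,\mathfrak h)$ be a pair, and let $\mathfrak n$ be a nilpotent ideal of $\mathfrak k$ with $\mathfrak k=\mathfrak h+\mathfrak n$. Let $\rho$ be a realization. There are coordinates $v_1,\dots,v_q$ centred at the base point, and positive integer weights $w_1,\dots,w_q$, such that each $\rho(\xi)v_i$ is a polynomial of weighted degree*

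* *at most $w_i$ for $\xi\in\mathfrak k$;*
* *at most $w_i-1$ for $\xi\in\mathfrak n$.*

*Proof.* We omit $\rho$ from the notation. Let $\mathfrak n=\mathfrak n^1\supset\mathfrak n^2\supset\cdots$ be the lower central series. Choose a basis $e'_1,\dots,e'_p,e_1,\dots,e_q$ of $\mathfrak n$ such that the $e'_i$ span $\mathfrak n\cap\mathfrak h$ and each $\mathfrak n^j$ is spanned by a subset of the basis. The *weight* of a basis vector is the largest $j$ for which it lies in $\mathfrak n^j$. Let $w_i$ be the weight of $e_i$.

The values of $e_1,\dots,e_q$ at the base point $o$ form a basis of the tangent space. Give the coordinates $(v_1,\dots,v_q)$ to the point reached from $o$ by flowing along $e_1$ for time $v_1$, then along $e_2$ for time $v_2$, and so on. For every analytic germ $\psi$ we then have
$$\partial^\alpha\psi(0)=(e^\alpha\psi)(o),\qquad e^\alpha=e_1^{\alpha_1}\cdots e_q^{\alpha_q}. \tag{7}$$

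Let $I$ be the augmentation ideal of the enveloping algebra of $\mathfrak n$. Since $\mathfrak n^j\subset I^j$, a monomial of total weight $j$ lies in $I^j$. Since $[\mathfrak n^i,\mathfrak n^j]\subset\mathfrak n^{i+j}$, reordering a product never lowers the weight. Hence $I^j$ is spanned by the ordered monomials $(e')^\beta e^\alpha$ of weight at least $j$.

Let $\mathcal O_j$ be the space of germs annihilated by $I^{j+1}$. By (7), every element of $\mathcal O_j$ is a polynomial of weighted degree at most $j$. From $[\mathfrak k,I^{j+1}]\subset I^{j+1}$ and $I^j\mathfrak n\subset I^{j+1}$ we get
$$\mathfrak k\,\mathcal O_j\subset\mathcal O_j,\qquad \mathfrak n\,\mathcal O_j\subset\mathcal O_{j-1}.$$
It remains to show that $v_i\in\mathcal O_{w_i}$.

The number $((e')^\beta e^\alpha v_i)(o)$ is zero if $\beta\ne0$, because the leftmost field vanishes at $o$. If $\beta=0$, it is zero unless $e^\alpha=e_i$, by (7). Therefore $(bv_i)(o)=0$ for all $b\in I^{w_i+1}$. Apply this to $e^\alpha b\in I^{w_i+1}$ and use (7). All Taylor coefficients of $bv_i$ vanish, so $bv_i=0$. ∎

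**Proposition 5.** *Let $\mathfrak g$ be the Lie algebra of a connected complex linear algebraic group $G$. For every subalgebra $\mathfrak h$, the pair $(\mathfrak g,\mathfrak h)$ has a polynomial realization.*

*Proof.* Write $G=G_0\ltimes N$, with $G_0$ reductive and $N$ the unipotent radical. Put $\mathfrak k=\mathfrak h+\mathfrak n$ and $\mathfrak k_0=\mathfrak k\cap\mathfrak g_0$, so that $\mathfrak k=\mathfrak k_0\oplus\mathfrak n$.

Apply Proposition 3 to $(\mathfrak g_0,\mathfrak k_0)$, obtaining $\sigma$ and $F$ in variables $x$. Then $\sigma$ is also a chart for $(\mathfrak g,\mathfrak k)$. The solutions of (1) for this larger pair are as follows.

* For $\xi\in\mathfrak g_0$, they are the polynomial $X_\xi$ and $\eta_\xi$ of Proposition 3.
* For $\xi\in\mathfrak n$, they are $X_\xi=0$ and $\eta_\xi=\operatorname{Ad}(\sigma)\xi$, which takes values in $\mathfrak n$.

Since $\sigma$ is a morphism on $\{F\ne0\}$, there is an integer $\nu\ge0$ such that $F^\nu\eta_\xi$ is polynomial for all $\xi\in\mathfrak n$.

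Take a realization $\rho$ of $(\mathfrak k,\mathfrak h)$ in the coordinates of Lemma 4. By Lemma 1, $\varphi(\xi)=X_\xi+\rho(\eta_\xi)$ is a realization of $(\mathfrak g,\mathfrak h)$. Replace the coordinates $v_i$ by
$$z_i=F(x)^{\nu w_i}\,v_i .$$
The functions $\varphi(\xi)x_j=X_\xi x_j$ are polynomial. Writing $\rho(\eta_\xi)v_i=\sum_\alpha c_\alpha(x)v^\alpha$, we have
$$\varphi(\xi)z_i=\nu w_i\,\frac{X_\xi F}{F}\,z_i+\sum_\alpha c_\alpha(x)\,F^{\nu(w_i-w\cdot\alpha)}\,z^\alpha .$$

The first term is polynomial by Proposition 3. If $\xi\in\mathfrak g_0$, the $c_\alpha$ are polynomial and only terms with $w\cdot\alpha\le w_i$ occur. If $\xi\in\mathfrak n$, the $F^\nu c_\alpha$ are polynomial and only terms with $w\cdot\alpha\le w_i-1$ occur. In both cases the sum is polynomial in $(x,z)$. ∎

## 6. Proofs of Theorems A and B

**Proposition 6.** *Let $(\mathfrak g,\mathfrak h)$ be any complex pair, and put $\mathfrak g_1=\mathfrak h+[\mathfrak g,\mathfrak g]$. Then $(\mathfrak g_1,\mathfrak h)$ has a polynomial realization.*

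*Proof.* By Ado's theorem we may assume $\mathfrak g\subset\mathfrak{gl}(V)$. Put $\mathfrak g'=[\mathfrak g,\mathfrak g]$ and $\mathfrak h'=\mathfrak h\cap\mathfrak g'$. By Chevalley's theorem, $\mathfrak g'$ is algebraic. Let $\mathfrak r$ be the solvable radical of $\mathfrak h$. A Levi subalgebra of $\mathfrak h$ lies in $\mathfrak g'$, so $\mathfrak g_1=\mathfrak r+\mathfrak g'$.

The algebra $\mathfrak r$ normalizes both $\mathfrak g'$ and $\mathfrak h'$. Normalizers of subspaces are algebraic, so the hull $\hat{\mathfrak r}$ normalizes them too. The external semidirect product $\hat{\mathfrak r}\ltimes\mathfrak g'$ is the Lie algebra of the semidirect product of the corresponding connected algebraic groups. By Proposition 5, the pair
$$(\hat{\mathfrak r}\ltimes\mathfrak g',\ \hat{\mathfrak r}\ltimes\mathfrak h')$$
has a polynomial realization. It restricts to a realization of $(\mathfrak r\ltimes\mathfrak g',\ \mathfrak r\ltimes\mathfrak h')$, which has the same codimension.

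The map $\pi:\mathfrak r\ltimes\mathfrak g'\to\mathfrak g_1$, $\pi(a,b)=a+b$, is a surjective homomorphism, and $\pi^{-1}(\mathfrak h)=\mathfrak r\ltimes\mathfrak h'$. Its kernel is an ideal contained in the isotropy algebra, so it acts by zero. The realization therefore descends to $(\mathfrak g_1,\mathfrak h)$. ∎

**Proof of Theorem B.** Case 1 is Proposition 5. In case 2 we have $\mathfrak g_1=\mathfrak g$, and Proposition 6 applies. ∎

**Proof of Theorem A.** Let $e_1,\dots,e_d$ be a basis of a complement to $\mathfrak g_1$ in $\mathfrak g$. In a Lie group with Lie algebra $\mathfrak g$, take the chart
$$\sigma(x)=\exp(x_1e_1)\cdots\exp(x_de_d)$$
for $(\mathfrak g,\mathfrak g_1)$. We have
$$\operatorname{Ad}(\sigma)=e^{x_1\operatorname{ad}e_1}\cdots e^{x_d\operatorname{ad}e_d},\qquad
\omega(\partial_i)=e^{x_1\operatorname{ad}e_1}\cdots e^{x_{i-1}\operatorname{ad}e_{i-1}}\,e_i .$$
By the Jordan normal form, all entries of these expressions lie in
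$$\mathcal E=\mathbb C[\,x_i,\ e^{\lambda x_i}: i\le d,\ \lambda\in\mathbb C\,].$$

Since $[\mathfrak g,\mathfrak g]\subset\mathfrak g_1$, we have $\operatorname{Ad}(\sigma)\xi\equiv\xi$ and $\omega(\partial_i)\equiv e_i$ modulo $\mathfrak g_1$. So if $\xi\equiv\sum c_ie_i$ modulo $\mathfrak g_1$, with $c_i\in\mathbb C$, the solution of (1) is
$$X_\xi=\sum c_i\partial_i,\qquad \eta_\xi=\operatorname{Ad}(\sigma)\xi-\sum c_i\,\omega(\partial_i)\ \in\ \mathcal E\otimes\mathfrak g_1 .$$

By Proposition 6, $(\mathfrak g_1,\mathfrak h)$ has a polynomial realization $\rho$ in variables $x_{d+1},\dots,x_n$. By Lemma 1, $\xi\mapsto X_\xi+\rho(\eta_\xi)$ is a realization of $(\mathfrak g,\mathfrak h)$. Its coefficients lie in $\mathcal E[x_{d+1},\dots,x_n]$. The uniqueness of realizations completes the proof. ∎

## 7. The real case

In this section an *exponential polynomial* is an element of the real algebra in Theorem C. We first adapt Section 4. Let $G$ be a connected reductive group defined over $\mathbb R$, with a Borel subgroup $B$ defined over $\mathbb R$. Let $\mathfrak h$ be a subalgebra of its real Lie algebra $\mathfrak g$.

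**Lemma 7.** *After conjugating $\mathfrak h$ by an element of $G(\mathbb R)$, the conclusions of Lemma 2 hold with $P$ and $L$ defined over $\mathbb R$.*

*Proof.* We complexify all Lie algebras and follow the proof of Lemma 2. The group $H$ is defined over $\mathbb R$. Moving $P$, $L$ and $Z$ by an element of $G$, we may assume $P\supset B$.

The group $G(\mathbb R)$ is Zariski dense in $G$ [Bo, 18.3]. So, after conjugating $\mathfrak h$ by a real element, the base point of $G/H$ lies in the open set $UZ^\circ$. Moving $L$ and $Z$ by an element of $U$, we may assume that it lies in $Z^\circ$. Then (3) holds and $L_1=P\cap H$.

Let $\mathfrak v$ be the Lie algebra of the unipotent radical of $B$. The space $\mathfrak v/[\mathfrak v,\mathfrak v]$ is canonically a direct sum of lines indexed by the simple roots. By (3),
$$\mathfrak v\cap\hat{\mathfrak h}=\mathfrak v\cap\mathfrak l_1=\mathfrak v\cap\mathfrak l .$$
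The image of this space in $\mathfrak v/[\mathfrak v,\mathfrak v]$ is the sum of the lines indexed by the simple roots of $L$. Thus a parabolic subgroup containing $B$ and satisfying (3) is determined by $B$ and $\hat{\mathfrak h}$. Both are stable under complex conjugation, so $P$ is defined over $\mathbb R$.

Now $L_1=P\cap H$ is a reductive $\mathbb R$-subgroup of $P$. By Mostow's theorem it lies in a Levi subgroup $L'$ of $P$ defined over $\mathbb R$. We have $[\mathfrak l,\mathfrak l]\subset[\mathfrak l',\mathfrak l']$, with equality by dimension. So (3) remains true with $L'$ in place of $L$.

Statements (a) and (b) were deduced from (3) alone. All subspaces in them are now defined over $\mathbb R$, so they also hold for the real forms. ∎

**Proposition 8.** *There are a chart $\sigma$ for $(\mathfrak g,\mathfrak h)$, with values in $G(\mathbb R)$, and a real polynomial $F$ with $F(o)=1$, such that:*

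* *all $X_\xi$, $\eta_\xi$ and $X_\xi(F)/F$ have exponential-polynomial coefficients;*
* *in every algebraic representation of $G$ over $\mathbb R$, the entries of $\sigma$ are exponential polynomials divided by powers of $F$.*

*Proof.* Take $P$ and $L$ as in Lemma 7, and choose a real subspace $\mathfrak y$ as in Proposition 3. The sum of the coroots of the roots in $\mathfrak u^-$ is a positive cocharacter $\mu_1$ of the centre of $L$, defined over $\mathbb R$. Let $a$ be its derivative.

Suppose first that $a\notin\mathfrak l_0$. Extend $a_1=a$ to a basis $a_1,\dots,a_r$ of a complement $\mathfrak a$ to $\mathfrak l_0$ in $\mathfrak l$, with $\mathfrak a$ central in $\mathfrak l$. Put
$$\mu(t)=\mu_1(t_1)\exp(t_2a_2+\dots+t_ra_r),\qquad \sigma=e^y\mu(t)e^u,$$
with base point $y=0$, $t=(1,0,\dots,0)$, $u=0$.

Equations (5) and (6) hold with $\dot t_j$ in place of $\dot t_j/t_j$ for $j\ge2$. Both $R$ and $\operatorname{Ad}(\mu(t))^{-1}|_{\mathfrak u}$ are now polynomial in $y,t_1,u$, with coefficients that are exponential polynomials in $t_2,\dots,t_r$. The substitution $t_1=sf^2$ of Step 4 gives the first assertion with $F=fs$. The second follows from the formula for $\sigma$.

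Suppose instead that $a\in\mathfrak l_0$. Then $\mathfrak c=0$, so $\mathfrak y=0$. Choose a basis $a_1,\dots,a_r$ of any complement to $\mathfrak l_0$ that is central in $\mathfrak l$. Put $\mu(t)=\exp(\sum t_ja_j)$ and $\sigma=\mu(t)e^u$. Equation (5) holds with $D_y=\mathrm{id}$ and with $\dot t_j$ in place of $\dot t_j/t_j$. Both assertions follow with $F=1$. ∎

**Proof of Theorem C.** First let $\mathfrak g$ be the Lie algebra of a real linear algebraic group, with quasi-split Levi subalgebra. The reductive factor $G_0$ then has a Borel subgroup defined over $\mathbb R$. Repeat the proof of Proposition 5 with Proposition 8 in place of Proposition 3. Polynomials in $x$ are replaced throughout by exponential polynomials, and we obtain an exponential-polynomial realization.

Now let $\mathfrak g$ be any real Lie algebra with quasi-split Levi subalgebra. In the proof of Proposition 6, the hull $\hat{\mathfrak r}$ is solvable, so $\hat{\mathfrak r}\ltimes\mathfrak g'$ has the same Levi factor as $\mathfrak g$. By the preceding paragraph, that proof gives an exponential-polynomial realization of $(\mathfrak g_1,\mathfrak h)$.

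Finally, the entries of $e^{x\operatorname{ad}e}$ are real exponential polynomials for every $e\in\mathfrak g$. So the proof of Theorem A gives the required realization of $(\mathfrak g,\mathfrak h)$. ∎

## 8. Sharpness and consequences

Exponentials cannot be avoided in general, and the bound $d$ in Theorem A is attained.

**Proposition 9.** *For every $d\ge1$ there is a transitive complex algebra with $\dim\mathfrak g/(\mathfrak h+[\mathfrak g,\mathfrak g])=d$ and the following property. If in some coordinates its coefficients are polynomial in $x_{k+1},\dots,x_n$, with arbitrary analytic dependence on $x_1,\dots,x_k$, then $k\ge d$.*

*Proof.* On $\mathbb C^{2d}$ with coordinates $p_i,q_i$, let $\mathfrak g$ be spanned by
$$\partial_{p_i},\qquad \partial_{q_i},\qquad e^{p_i}\partial_{q_i},\qquad e^{\sqrt2\,p_i}\partial_{q_i}\qquad(1\le i\le d).$$
The last three families span $\mathfrak h+[\mathfrak g,\mathfrak g]$, which therefore has codimension $d$.

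The functions $a_i=e^{p_i}$ and $b_i=e^{\sqrt2p_i}$ are ratios of pointwise proportional fields of $\mathfrak g$. So they restrict to rational functions on each slice where $x_1,\dots,x_k$ are constant. They satisfy
$$db_i/b_i=\sqrt2\,da_i/a_i .$$
If $a_i$ were nonconstant on a slice, taking residues along a component of its divisor would show that $\sqrt2$ is rational. Hence the independent functions $p_1,\dots,p_d$ depend only on $x_1,\dots,x_k$, and $k\ge d$. ∎

The next corollary extends to all dimensions the polynomiality seen in Lie's lists of primitive algebras and of irreducible contact algebras (for the latter see [DK]).

**Corollary 10.** *Let $\mathfrak g$ be complex and transitive. Suppose that either $\mathfrak h$ is a maximal subalgebra, or $\mathfrak g$ preserves a contact structure and $\mathfrak h$ acts irreducibly on the contact hyperplane. Then $\mathfrak g$ has polynomial coefficients in suitable coordinates.*

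*Proof.* By Theorem B, it suffices to show that $\mathfrak g_1=\mathfrak h+[\mathfrak g,\mathfrak g]$ equals $\mathfrak g$.

In the first case, the only alternative is $\mathfrak g_1=\mathfrak h$. Then $\mathfrak h$ is an ideal, so $\mathfrak h=0$ and $\mathfrak g=\mathbb C\partial_x$, which is polynomial.

In the second case, let $W\subset\mathfrak g/\mathfrak h$ be the contact hyperplane. It is irreducible of dimension at least two, so $W=\mathfrak hW\subset\mathfrak g_1/\mathfrak h$. The preimage of $W$ in $\mathfrak g$ is not a subalgebra, because the contact distribution is not integrable. Hence $\mathfrak g_1=\mathfrak g$. ∎

Proposition 3 also gives more than Theorem B for reductive algebras, since the functions $\eta_\xi$ are polynomial. By (2), for every $\mathfrak h$-module $V$ the operators $X_\xi+\eta_\xi$ define an action of $\mathfrak g$ on $\mathbb C[x]\otimes V$. So a single coordinate system gives polynomial first-order operators on all local homogeneous vector bundles.

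Two related questions are not settled here. One is the real conjecture for Levi factors that are not quasi-split, such as compact ones. The other is whether, for contact algebras, the coordinates in Theorem A can be chosen to be Darboux coordinates.

## References

[Bo] A. Borel, *Linear Algebraic Groups*, 2nd ed., Springer, 1991.

[BLV] M. Brion, D. Luna, Th. Vust, Espaces homogènes sphériques, *Invent. Math.* 84 (1986), 617–632.

[DK] B. M. Doubrov, B. P. Komrakov, Contact Lie algebras of vector fields on the plane, *Geom. Topol.* 3 (1999), 1–20.

[D1] J. Draisma, On a conjecture of Sophus Lie, in *Differential Equations and the Stokes Phenomenon*, World Scientific, 2002, 65–87.

[D2] J. Draisma, Transitive Lie algebras of vector fields: an overview, *Qual. Theory Dyn. Syst.* 11 (2012), 39–60; arXiv:1107.2836.

[GG] K. Grabowska, J. Grabowski, Solvable Lie algebras of vector fields and a Lie's conjecture, *SIGMA* 16 (2020), 065.

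[Gr] J. Grabowski, Remarks on nilpotent Lie algebras of vector fields, *J. Reine Angew. Math.* 406 (1990), 1–4.

[GP] D. Gromada, S. Pošta, On classification of Lie algebra realizations, arXiv:1703.00808.

[GS] V. Guillemin, S. Sternberg, An algebraic model of transitive differential geometry, *Bull. Amer. Math. Soc.* 70 (1964), 16–47.

[Ka] M. Kawski, Nilpotent Lie algebras of vectorfields, *J. Reine Angew. Math.* 388 (1988), 1–17.

[Kn] F. Knop, The asymptotic behavior of invariant collective motion, *Invent. Math.* 116 (1994), 309–328.

[LE] S. Lie, with F. Engel, *Theorie der Transformationsgruppen*, vol. III, Teubner, Leipzig, 1893.

[Mo] G. D. Mostow, Fully reducible subgroups of algebraic groups, *Amer. J. Math.* 78 (1956), 200–221.

[Ti] D. A. Timashev, *Homogeneous Spaces and Equivariant Embeddings*, Springer, 2011; arXiv:math/0602228.
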